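\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Rigidity of commuting Anosov diffeomorphisms]
{Rigidity of Commuting Anosov Diffeomorphisms on Arbitrary Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider smooth $\Z^l$-actions with a transitive Anosov element on arbitrary closed manifolds. We assume that at a positive proportion of the periodic points the isotropy representation has no rank-one factor. This holds, for instance, if all nonzero elements of some $\Z^2$ are Anosov. We prove that every continuous invariant tensor, splitting or connection is then $C^\infty$. It follows that the action is smoothly conjugate to an affine action on an infranilmanifold as soon as it preserves a symplectic form, a pseudo-Riemannian metric or a continuous connection. This establishes the Katok--Spatzier conjecture for these actions.
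\end{abstract}

\maketitle

\section{Introduction}

A smooth action $\alpha$ of $\Z^l$ on a closed connected manifold $M$ is called \emph{Anosov} if one of its elements is an Anosov diffeomorphism. We call it \emph{algebraic} if it is smoothly conjugate to an action by affine maps of an infranilmanifold. Here and below, smooth means $C^\infty$. A.~Katok and R.~Spatzier conjectured that every Anosov action without rank-one factors is algebraic.

When $M$ is known to be a nilmanifold, the conjecture was proved by F.~Rodriguez Hertz and Z.~Wang \cite{RW}, following D.~Fisher, B.~Kalinin and R.~Spatzier \cite{FKS}. Both proofs start from the Franks--Manning conjugacy to an action by automorphisms. They then use the exponential mixing theorem of A.~Gorodnik and R.~Spatzier \cite{GS}, which was motivated by this application.

On an arbitrary manifold there is no model to start from and no mixing estimate, and much less is known. Totally Cartan actions, whose coarse Lyapunov foliations are one-dimensional, were classified by R.~Spatzier and K.~Vinhage \cite{SV}, after \cite{KSp}. D.~Damjanovi\'c, R.~Spatzier, K.~Vinhage and D.~Xu \cite{DSVX} allow higher-dimensional foliations in the presence of invariant conformal structures. B.~Kalinin and V.~Sadovskaya \cite{KS1} and D.~Damjanovi\'c and D.~Xu \cite{DX} treat totally nonsymplectic actions under integrability, nonresonance or pinching conditions. All these works assume that the Anosov elements have a dense set of directions. One Anosov element is known to suffice for actions of maximal rank \cite{KRH}.

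In this paper we obtain rigidity from the action of the stabilisers of periodic points. The method needs only one Anosov element. It uses no rate of mixing, and it allows Jordan blocks, resonances and negatively proportional Lyapunov exponents.

\subsection{Main results}
Let $a\in\alpha(\Z^l)$ be Anosov. The sets $\Fix(a^n)$ are finite and $\alpha$-invariant, so the stabiliser $Z_q$ of a periodic point $q$ has finite index in $\Z^l$. The joint eigenvalues of its representation on $T_qM$ are homomorphisms $\lambda:Z_q\to\C^\times$. We say that $q$ is \emph{of higher rank} if every group $\lambda(Z_q)$ has rank at least two. Our irreducibility assumption is
\begin{equation}\tag{HR}\label{HR}
\limsup_{n\to\infty}\frac{\#\{q\in\Fix(a^n):\ q\text{ is of higher rank}\}}{\#\Fix(a^n)}>0 .
\end{equation}
This is an infinitesimal form of the absence of rank-one factors. If $\alpha$ has a smooth rank-one factor of positive dimension, then no periodic point is of higher rank. For toral automorphisms, \eqref{HR} is equivalent to the absence of rank-one factors. If all nonzero elements of a subgroup $\Z^2\subset\Z^l$ are Anosov, then each $\lambda$ is injective on $\Z^2\cap Z_q$, and so every periodic point is of higher rank.

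\begin{theorem}\label{th:symp}
Let $\alpha$ be a smooth $\Z^l$-action on a closed connected manifold $M$ which preserves a symplectic form, a pseudo-Riemannian metric, or any continuous nondegenerate bilinear form on $TM$. If $\alpha$ has an Anosov element satisfying \eqref{HR}, then $\alpha$ is algebraic.

In particular, $\alpha$ is algebraic if all nonzero elements of some subgroup $\Z^2\subset\Z^l$ are Anosov.
\end{theorem}

Thus a symplectic Anosov action is either algebraic, or has an infinitesimal rank-one factor at asymptotically all of its periodic points. The Lyapunov exponents of a symplectic action come in opposite pairs, so these actions lie at the other extreme from those of \cite{KS1,DX}. Nothing is assumed about the dimensions of the Lyapunov spaces or their continuity.

Without a bilinear form, we obtain necessary and sufficient conditions.

\begin{theorem}\label{th:equiv}
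Let $\alpha$ be a smooth $\Z^l$-action on a closed connected manifold $M$, with a transitive Anosov element $a$ satisfying \eqref{HR}. The following are equivalent.
\begin{enumerate}
\item[(i)] $\alpha$ is algebraic.
\item[(ii)] All periodic orbits of $a$ have the same Lyapunov exponents, counted with multiplicity.
\item[(iii)] There are a continuous $\alpha$-invariant splitting $TM=\bigoplus_i E_i$ and elements $z_i\in\Z^l$ such that, at every point,
\[
\|D\alpha(z_i)|_{E_i}\|^2\,\|(D\alpha(z_i)|_{E_i})^{-1}\|<1 .
\]
\item[(iv)] $\alpha$ preserves a continuous affine connection.
\end{enumerate}
\end{theorem}

\subsection{Regularity of invariant structures}
Both theorems come from a regularity theorem which requires no geometric structure. By an \emph{equivariant bundle} we mean a smooth real vector bundle $\cE\to M$ with an action of $\Z^l$ by smooth bundle automorphisms covering $\alpha$.

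\begin{theorem}\label{th:reg}
Let $\alpha$ be a smooth $\Z^l$-action on a closed connected manifold $M$, with a transitive Anosov element $a$ satisfying \eqref{HR}. Then every continuous invariant section of an equivariant bundle is smooth. In particular, every continuous invariant tensor, splitting or connection on $M$ is smooth, and so are the stable and unstable foliations of $a$.
\end{theorem}

Once this is known, we identify the manifold by a theorem of Y.~Benoist and F.~Labourie \cite{BL}.

To prove Theorem \ref{th:reg}, we encode the section by a finite-dimensional space of continuous functions on each unstable leaf. We show, one direction at a time, that these functions are polynomials in normal coordinates. At a periodic point of higher rank, the stabiliser acts nondiscretely on a line or a plane transverse to the directions already treated. This forces a differential equation along a linear vector field centred at that point. The equation passes to typical points. The invariance principle then shows that the same linear vector field works for all centres on a leaf, and this gives one more polynomial direction.

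Several ingredients are adapted from earlier work. Nondiscrete groups of multipliers at a periodic point were used by H.~Furstenberg \cite{Fu} and D.~Berend \cite{Be}, and for rigidity on tori by F.~Rodriguez Hertz \cite{RH}. Our spaces of functions are analogous to the templates of M.~Tsujii and Z.~Zhang \cite{TZ}. The normal coordinates are those of \cite{GK,KS2}, and the invariance principle is due to F.~Ledrappier \cite{Le}.

We do not prove the full Katok--Spatzier conjecture. Condition \eqref{HR} is stronger than the absence of rank-one factors, and we do not know whether it implies the conditions of Theorem \ref{th:equiv} by itself. Our argument restricts sections to proper submanifolds of periodic leaves, so it does not apply to merely measurable objects such as the Oseledets splitting.

\section{Polynomial structures on unstable leaves}\label{sec:poly}

In this section we construct normal coordinates on unstable leaves. We need them at most periodic points as well as at typical points, with uniform bounds, and for this reason we give the construction in full. Section \ref{sec:regular} describes the relevant sets of points, and Sections \ref{sec:degree}--\ref{sec:charts} produce the coordinates. Condition \eqref{HR} is not used here.

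\subsection{Notation}\label{sec:notation}
We fix $\alpha$, a transitive Anosov element $a$, an equivariant bundle $\cE$ and a continuous invariant section $S$ of $\cE$. We write $z$ for $\alpha(z)$. Choose metrics and constants $\kappa,L>0$ so that $\|Da^{-1}|_{E^u}\|\le e^{-\kappa}$ and $a^{\pm1}$ act on $\cE^*$ with norm at most $e^L$.

Let $W(x)$ be the unstable leaf of $a$ through $x$, and $W_R(x)$ the ball of radius $R$ about $x$ in this leaf. The leaves are dense in $M$ and are permuted by $\alpha$. They have uniformly bounded geometry and vary continuously in the $C^\infty$ topology. We define $C^k$-norms along leaves by covariant derivatives.

A Markov partition gives a mixing subshift of finite type $(\Sigma,\sigma)$ and a H\"older surjection $\omega\mapsto x_\omega$ onto $M$ with $x_{\sigma\omega}=ax_\omega$. Put $W_\omega=W(x_\omega)$. Let $\nu$ be the measure of maximal entropy of $\sigma$, and $h$ its entropy. We use the following standard facts \cite{Bo,KH}.
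\begin{itemize}
\item $\nu$ is a mixing Markov measure, and cylinders of length $n$ have measure comparable to $e^{-hn}$.
\item $e^{-hn}\sum_{\omega\in\Fix(\sigma^n)}\delta_\omega\to\nu$ and $\#\Fix(a^n)\sim e^{hn}$. All but $o(e^{hn})$ points of $\Fix(a^n)$ come from $\Fix(\sigma^n)$.
\item The sequences with the same \emph{past} $(\omega_j)_{j\le0}$ as $\omega$ form a set on which the conditional measure of $\nu$ has full support. Its image $R(\omega)$ is a compact subset of $W_\omega$. For almost every $\omega$, it is a neighbourhood of $x_\omega$ in $W_\omega$.
\end{itemize}

Let $\chi_1<\dots<\chi_m$ be the Lyapunov exponents of $Da|_{E^u}$ with respect to $\nu$, so that $\chi_1\ge\kappa$. Let $V=V_1\oplus\dots\oplus V_m$ be a Euclidean space in which $\dim V_i$ is the multiplicity of $\chi_i$. We give the coordinates of $V_i$ weight $\chi_i$, and denote by $\Pol_i$ the span of the monomials of weight at most $\chi_i$, constants included. The symbols $V_{\ge i}$, $V_{>i}$ and $V_{<i}$ denote the corresponding partial sums.

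Fix an integer $r$ with $r\kappa>2L+\chi_m+2$. Let $J(\R)$ and $J(\cE^*)$ be the bundles of $r$-jets along unstable leaves of functions and of sections of $\cE^*$. Pull-back by $a$ defines a cocycle over $\sigma^{-1}$ on each of
\begin{equation}\label{eq:three}
(E^u)^*,\qquad J(\R),\qquad J(\cE^*).
\end{equation}
These cocycles are H\"older. Indeed, local unstable manifolds depend H\"older continuously on the point in $C^0$, and hence in $C^r$ by interpolation. The exponents on $(E^u)^*$ are the $\chi_i$. Filtering by order of vanishing, we see that the exponents on $J(\R)$, with multiplicity, are the weights of the monomials with at most $r$ factors.

Choose $T\in(L+\chi_m+1,L+\chi_m+2)$ which is not an exponent of any of the three cocycles. Note that
\begin{equation}\label{eq:T}
T+L<r\kappa .
\end{equation}
Choose $0<\gamma<\min(1,\kappa/6)$ so that any two distinct numbers among these exponents and $T$ differ by more than $3\gamma$. Put $\epsilon=\gamma/r$.

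\subsection{Regular points}\label{sec:regular}
Let $J$ be one of the bundles \eqref{eq:three}, and let $t_j$ be its exponents, listed with multiplicity. A basis $(e_j)$ of $J_x$ is \emph{$K$-regular} if
\begin{equation}\label{eq:regular}
K^{-1}e^{-\epsilon n}\le
\frac{\|(a^n)^*\sum_jc_je_j\|}{\max_j|c_j|e^{t_jn}}\le Ke^{\epsilon n}
\qquad\text{for all $n\ge0$ and $c\ne0$.}
\end{equation}
Let $\Lambda_K$ be the set of $\omega$ such that all three bundles have $K$-regular bases at $x_\omega$. A limit of $K$-regular bases is $K$-regular, so $\Lambda_K$ is compact. By the Oseledets theorem, $\nu(\Lambda_K)\to1$ as $K\to\infty$. We put
\[
\Omega_K=\supp(\nu|_{\Lambda_K})\subset\Lambda_K .
\]
The next lemma is a variant of the closing lemma of A.~Katok \cite{Kat}.

\begin{lemma}\label{l:closing}
For every $\eta>0$ there is $K$ such that
\[
\limsup_{n\to\infty}e^{-hn}\,\#(\Fix(\sigma^n)\setminus\Omega_K)\le\eta .
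\]
\end{lemma}

\begin{proof}
We write the argument for one cocycle; all choices can be made for the three at once. In a H\"older trivialisation over $\Sigma$, the cocycle is a matrix function $\mathsf A$. There is $\theta>0$ such that $\|\mathsf A(\omega)-\mathsf A(\omega')\|\ll e^{-\theta j}$ whenever $\omega$ and $\omega'$ agree on $[-j,j]$.

Fix $0<\delta<\min(\epsilon,\theta)/4$. The Oseledets--Pesin reduction theorem \cite[Supplement]{KH} gives a tempered measurable matrix function $\mathsf C$ such that
\begin{equation}\label{eq:block}
\mathsf C(\sigma^{-1}\omega)^{-1}\mathsf A(\omega)\mathsf C(\omega)
\end{equation}
is block diagonal, and the block of an exponent $t$ has singular values in $[e^{t-\delta},e^{t+\delta}]$. Choose a compact set $\Sigma_0$ with $\nu(\Sigma_0)>1-\eta$ on which $\mathsf C$ is continuous, and on which $\|\mathsf C(\sigma^j\omega)^{\pm1}\|\le K_0e^{\delta|j|}$ for all $j\in\Z$.

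Let $p$ be a large integer, and let $n>p$. For $\omega\in\Fix(\sigma^n)$, let $[\omega]$ be the cylinder of sequences agreeing with $\omega$ on $[-n-p,p]$. Call $\omega$ \emph{good} if $\nu([\omega]\cap\Sigma_0\cap\sigma^n\Sigma_0)>0$. Up to a null set, the cylinders of the other points lie in
\[
\bigcup_Z\big((Z\setminus\Sigma_0)\cap\sigma^nZ\big)\cup\big(Z\cap\sigma^n(Z\setminus\Sigma_0)\big),
\]
where $Z$ runs over the cylinders on $[-p,p]$. By mixing, the upper limit of the measure of this set is at most
$2\sum_Z\nu(Z\setminus\Sigma_0)\nu(Z)\ll\eta e^{-2hp}$. The cylinders $[\omega]$ are disjoint and have measure $\gg e^{-h(n+2p)}$. So for large $n$ only $O(\eta e^{hn})$ points are not good, with a constant depending only on $\Sigma$. It remains to find $p$ and $K$, independent of $n$, for which all good points lie in $\Omega_K$.

Let $\omega$ be good, and fix $\omega'\in[\omega]\cap\Sigma_0\cap\sigma^n\Sigma_0$. Let $U$ be the set of points of $\Sigma_0$ that agree with $\omega$ on $[-p,p]$. It has positive measure and contains $\omega'$ and $\sigma^{-n}\omega'$. For $k\ge1$, let $U_k$ consist of the sequences $\zeta$ that agree with $\omega$ on $[-kn,kn]$ and for which $\sigma^{-kn}\zeta$ has the same past as some $\omega''\in U$. By the Markov property $\nu(U_k)>0$, and $U_k$ shrinks to $\omega$ as $k\to\infty$. So it suffices to show that $U_k\subset\Lambda_K$.

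For $\zeta\in U_k$, define
\[
\zeta^{(j)}=\sigma^{-(j\bmod n)}\omega'\quad(0\le j<kn),\qquad
\zeta^{(j)}=\sigma^{-(j-kn)}\omega''\quad(j\ge kn).
\]
Let $\mathsf C_j=\mathsf C(\zeta^{(j)})$, and let $\rho_j$ be the distance from $j$ to $\{0,n,\dots,kn\}$. Then $\|\mathsf C_j^{\pm1}\|\le K_0e^{\delta\rho_j}$, and $\sigma^{-j}\zeta$ agrees with $\zeta^{(j)}$ on $[-p-\rho_j,p+\rho_j]$. Hence
\[
\mathsf C_{j+1}^{-1}\,\mathsf A(\sigma^{-j}\zeta)\,\mathsf C_j
\]
differs from the matrix \eqref{eq:block} at $\zeta^{(j)}$ by $O(K_0^2e^{-\theta p})$, plus, when $\rho_{j+1}=0$, an error controlled by the oscillation of $\mathsf C$ on $U$. Both errors tend to zero as $p\to\infty$, uniformly in $n,k,j,\omega$ and $\zeta$.

Dominated splittings persist under uniformly small perturbations. So for large $p$ this sequence of matrices has an invariant splitting uniformly close to the coordinate splitting, with rates within $2\delta$ of the exponents. Take orthonormal bases of its summands at $j=0$ and apply $\mathsf C_0$. Since $\rho_j\le j$ and $3\delta<\epsilon$, the result satisfies \eqref{eq:regular} with $K=O(K_0)$.
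\end{proof}

\subsection{Sections of finite degree}\label{sec:degree}
In this subsection, a \emph{section} is a smooth function on a leaf or a smooth section of $\cE^*$ along a leaf. For a section $\phi$ on $W=W(x)$, put
\[
\deg\phi=\sup_k\,\limsup_{n\to\infty}\frac1n\log\|(a^n)^*\phi\|_{C^k(W_1(a^{-n}x))}.
\]
Since $a^{-1}$ contracts the leaves, this number depends neither on $x\in W$ nor on the choice of the radius $1$. Since every $z\in\Z^l$ commutes with $a$, we have $\deg z^*\phi=\deg\phi$. For functions, $\deg(\phi\psi)\le\deg\phi+\deg\psi$.

Suppose that a section $\psi$ has zero $r$-jet at $a^{-n}x$. Then for $k>r$,
\begin{equation}\label{eq:flat}
\|(a^n)_*\psi\|_{C^k(W_R(x))}\ll_{k,R}e^{(L-r\kappa)n}\|\psi\|_{C^k(W_R(a^{-n}x))}.
\end{equation}
Indeed, each derivative of positive order of $a^{-n}$ along the leaves is $O(e^{-\kappa n})$. The action of $a^n$ on the fibre over $a^{-n}y$ is $O(e^{Ln})$, as are its derivatives in $y$. For $j\le r$, Taylor's formula bounds the $j$-th derivative of $\psi$ on $a^{-n}W_R(x)$ by $O(e^{-(r-j)\kappa n}\|\psi\|_{C^k})$. The chain rule now gives \eqref{eq:flat}.

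\begin{lemma}\label{l:ext}
\begin{enumerate}
\item[(i)] A section of degree at most $T$ is determined by its $r$-jet at one point.
\item[(ii)] Let $t\le T$, and let $e$ be an $r$-jet at $x$ with $\|(a^n)^*e\|\le Ke^{tn}$ for $n\ge0$. Then $e$ is the jet of a section $\phi_e$ such that
\[
\|(a^n)^*\phi_e\|_{C^k(W_1(a^{-n}x))}\ll_kKe^{tn}\qquad(n\ge0).
\]
For fixed $K$ and $t$, the section $\phi_e$ depends continuously on $(x,e)$, in the $C^\infty$ topology on balls in the leaves.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\deg\phi\le T$ and $\phi$ has zero jet at $x$, apply \eqref{eq:flat} to $\psi=(a^n)^*\phi$. By \eqref{eq:T}, letting $n\to\infty$ gives $\phi=0$. This proves (i).

For (ii), extend the jet $(a^n)^*e$ to a section $\psi_n$ by taking its Taylor polynomial in exponential coordinates and multiplying by a fixed cutoff. Then $\|\psi_n\|_{C^k}\ll_kKe^{tn}$, and $a_*\psi_{n+1}-\psi_n$ has zero jet at $a^{-n}x$. By \eqref{eq:flat} and \eqref{eq:T}, the series
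\[
\phi_e=\psi_0+\sum_{n\ge0}(a^n)_*(a_*\psi_{n+1}-\psi_n)
\]
converges geometrically in every $C^k(W_R(x))$, uniformly in $(x,e)$. This gives continuity and the estimate for $n=0$. The other estimates follow from $(a^n)^*\phi_e=\phi_{(a^n)^*e}$.
\end{proof}

\begin{lemma}\label{l:lift}
Let $J$ be one of the bundles \eqref{eq:three}, and $(e_j)$ a regular basis of $J_x$. Let $\pi:J\to J'$ be a continuous surjective bundle map commuting with $a^*$. If $e'\in J'_x$ satisfies $\|(a^n)^*e'\|\ll e^{tn}$, then $e'$ lies in the span of the vectors $\pi e_j$ with $t_j\le t+\epsilon$.
\end{lemma}

\begin{proof}
Lift $(a^n)^*e'$ to a vector of norm $O(e^{tn})$ and push it forward by $a^n$. The result is a lift of $e'$. By \eqref{eq:regular}, its $j$-th coordinate is $O(e^{(t+\epsilon-t_j)n})$, which tends to zero if $t_j>t+\epsilon$. Since subspaces of $J'_x$ are closed, the claim follows.
\end{proof}

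\subsection{Normal charts}\label{sec:charts}
A \emph{normal chart} on a leaf $W$ is a diffeomorphism $\xi:W\to V$ such that, for every $i$, the functions of degree at most $\chi_i+\gamma$ are exactly the functions in $\xi^*\Pol_i$. It is \emph{centred} at $x$ if $\xi(x)=0$. If $\xi$ is a normal chart on $zW$, then $\xi\circ z$ is a normal chart on $W$.

The normal charts on a leaf, if there are any, form one orbit of the group $G$ of diffeomorphisms of $V$ that preserve every $\Pol_i$. This group contains the translations and the block diagonal linear isomorphisms. Each $g\in G$ has the form
\begin{equation}\label{eq:triangular}
g(v)_i=L_iv_i+p_i(v_1,\dots,v_{i-1}),
\end{equation}
with $L_i\in GL(V_i)$ and with polynomials $p_i$ of ordinary degree at most $r$.

Let $\cQ(W)$ be the space of sections of $\cE^*$ along $W$ of degree at most $T$, and let
\[
\cF(W)=\{\phi(S):\ \phi\in\cQ(W)\}.
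\]
This is a space of continuous functions on $W$. Since $S$ is invariant,
\begin{equation}\label{eq:equiv}
z^*\cF(zW)=\cF(W)\qquad\text{for all }z\in\Z^l .
\end{equation}
Given a normal chart, we regard these functions as functions on $V$.

\begin{proposition}\label{p:charts}
There are integers $N_0$ and $D$ such that the following holds for every $K$ and every $\omega\in\Lambda_K$.
\begin{enumerate}
\item[(i)] $\dim\cQ(W_\omega)=N_0$, and the values of these sections at $x_\omega$ span the fibre of $\cE^*$.
\item[(ii)] $W_\omega$ has a normal chart.
\item[(iii)] In any normal chart, every $f\in\cF(W_\omega)$ satisfies $|f(v)|\ll(1+|v|)^D$.
\item[(iv)] Let $\omega^{(k)}\to\omega$ in $\Lambda_K$, and let $\xi$ be a normal chart centred at $x_\omega$. Along a subsequence, there are normal charts $\xi^{(k)}$ centred at $x_{\omega^{(k)}}$ whose inverses converge to $\xi^{-1}$ in $C^1$ on compact sets. In these charts, every $f\in\cF(W_\omega)$ is a locally uniform limit of functions in $\cF(W_{\omega^{(k)}})$.
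\end{enumerate}
\end{proposition}

\begin{proof}
Put $x=x_\omega$ and fix $K$-regular bases at $x$. By Lemma \ref{l:ext} and \eqref{eq:regular}, taking jets identifies $\cQ(W_\omega)$ with the span of the basis vectors of $J(\cE^*)$ whose exponent is less than $T$. Lemma \ref{l:lift}, applied to the evaluation map $J(\cE^*)\to\cE^*$ with $t=L$, completes the proof of (i).

Next we apply Lemma \ref{l:lift} to the differential $J(\R)\to(E^u)^*$. For each $i$, this map sends the span of the basis vectors of exponent at most $\chi_i$ onto the corresponding span in $(E^u)^*$. Hence Lemma \ref{l:ext} extends each basis covector of exponent $t_j$ to a function $\xi_j$ with $\xi_j(x)=0$ and
\[
\|\xi_j\circ a^n\|_{C^k(W_1(a^{-n}x))}\ll_k e^{(t_j+\epsilon)n}.
\]
These functions define a map $\xi:W_\omega\to V$.

Let $\Delta$ act on $V_i$ by $e^{\chi_i}$. The map $\Delta^{-n}\circ\xi\circ a^n$ has $C^2$-norm $O(e^{\epsilon n})$ on $W_1(a^{-n}x)$. By \eqref{eq:regular}, the inverse of its differential at $a^{-n}x$ has norm $O(e^{\epsilon n})$. By the inverse function theorem, it embeds a ball of radius comparable to $e^{-2\epsilon n}$, and the image contains a ball about $0$ of radius $\gg e^{-3\epsilon n}$. Since $\epsilon<\kappa/6$, there are $c>0$ and open sets $O_n$ on which $\xi$ is an embedding, such that
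\begin{equation}\label{eq:exhaust}
W_{ce^{\kappa n/2}}(x)\subset O_n\subset a^nW_1(a^{-n}x),\qquad
\xi(O_n)\supset\{|v|<ce^{\kappa n/2}\}.
\end{equation}
Therefore $\xi$ is a diffeomorphism onto $V$.

A monomial in $\Pol_i$ has at most $r$ factors, so its pull-back by $\xi$ has degree at most $\chi_i+r\epsilon=\chi_i+\gamma$. Conversely, a function of degree at most $\chi_i+\gamma$ is determined by its jet at $x$. By \eqref{eq:regular}, this jet lies in the span of the basis vectors of exponent at most $\chi_i$, which has dimension $\dim\Pol_i$. So $\xi$ is a normal chart, proving (ii).

If $f=\phi(S)\in\cF(W_\omega)$, then $f\circ a^n=((a^n)^*\phi)(S)$, so $|f|\ll e^{Tn}$ on $O_n$. By \eqref{eq:exhaust}, we get $|f(v)|\ll(1+|v|)^{2T/\kappa}$ in the chart $\xi$. In view of \eqref{eq:triangular}, part (iii) holds with any $D\ge2rT/\kappa$.

For (iv), pass to a subsequence along which the regular bases converge. The surjections used to construct $\xi$ then converge to surjections, so the lifts of the basis covectors can be chosen convergent. By Lemma \ref{l:ext}, the resulting charts converge to a normal chart on $W_\omega$, and the bases of the spaces $\cQ$ converge to a basis of $\cQ(W_\omega)$. The constant in \eqref{eq:exhaust} is uniform, so the inverse charts also converge. Since $S$ is continuous, the corresponding elements of $\cF$ converge locally uniformly. Finally, composing with a fixed element of $G$ makes the limit chart equal to the given one.
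\end{proof}

We record one consequence of the construction. For almost every $\omega$, the differential of a normal chart at $x_\omega$ identifies $V_{\ge i}$ with the sum of the Oseledets spaces of exponent at least $\chi_i$.

\section{Regularity of invariant sections}

In this section we prove Theorem \ref{th:reg}. Section \ref{sec:aux} contains two auxiliary results. In Sections \ref{sec:tame}--\ref{sec:typical} we show that $S$ is smooth along the unstable leaf of a suitable periodic point, and in Section \ref{sec:general} we pass to all of $M$.

\subsection{Auxiliary results}\label{sec:aux}
We shall repeatedly use the following observation. A family of functions spans a space of dimension at most $N$ if and only if all $(N+1)\times(N+1)$ determinants formed from their values vanish. This property is therefore preserved under pointwise limits.

\begin{lemma}\label{l:function}
Let $P$ be a real vector space of dimension $1$ or $2$, and let $A\in\End(P)$ be nonzero, with eigenvalues of equal absolute value. Let $\varphi:P\to\R$ be continuous. Suppose that for every $c\in P$ the functions
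\[
b\mapsto\varphi(c+e^{tA}b),\qquad t\in\R,
\]
span a space of dimension at most $N$. Then for every nonzero $w\in A(P)$, the function $\varphi$ is a polynomial on each line parallel to $w$.
\end{lemma}

\begin{proof}
Write $w=Ab_0$. For each $c$, the functions $b\mapsto\varphi(c+e^{tA}(b-c))$ span a space of dimension at most $N$. Take $c=-Rb_0$ and $t=\tau/R$, and let $R\to\infty$. Then $c+e^{tA}(b-c)\to b+\tau w$. Hence the translates $\varphi(\cdot+\tau w)$ span a space of dimension at most $N$. It follows that the functions $\tau\mapsto\varphi(b+\tau w)$ satisfy one nontrivial linear differential equation with constant coefficients, independent of $b$ and of order at most $N$.

The map $A$ is either invertible or nilpotent.

\emph{Case 1:} $A$ is invertible. Applying the above to a basis of $P$, we see that $\varphi=\sum_\theta p_\theta e^{\theta}$ is a finite sum, with polynomials $p_\theta\ne0$ and distinct complex linear forms $\theta$, called the frequencies. The frequencies of $\varphi\circ e^{tA}$ are the forms $\theta\circ e^{tA}$. A finite-dimensional space of such sums involves only finitely many frequencies. So $\theta\circ A=0$, and hence $\theta=0$.

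\emph{Case 2:} $A$ is nilpotent. In suitable coordinates, $A(b_1,b_2)=(b_2,0)$. Let $\Theta(y)\subset\C$ be the set of frequencies of $\varphi(\cdot,y)$. By the first paragraph, $\bigcup_y\Theta(y)$ is finite. By the hypothesis with $c=0$, the functions $t\mapsto\varphi(ty,y)$ also satisfy one common equation, so $\bigcup_yy\,\Theta(y)$ is finite. Hence $\Theta(y)\subset\{0\}$ for all but finitely many $y$. For these $y$, the function $\varphi(\cdot,y)$ is a polynomial of degree less than $N$. By continuity, the same is true for all $y$.
\end{proof}

The second result is the invariance principle; see \cite[Th.~1]{Le} or \cite[Th.~B]{AV}.

\begin{theorem}[F.~Ledrappier]\label{th:ledr}
Let $\vartheta$ be an ergodic automorphism of a standard probability space $(Y,\nu_Y)$. Let $\mathcal B$ be a $\sigma$-algebra with $\vartheta^{-1}\mathcal B\subset\mathcal B$ whose iterates generate. Let $\mathsf A:Y\to GL(n,\R)$ be $\mathcal B$-measurable, with $\log\|\mathsf A^{\pm1}\|$ integrable and with all Lyapunov exponents equal. Consider a probability measure on $Y\times\mathbb P(\R^n)$ that projects to $\nu_Y$ and is invariant under $(\omega,[v])\mapsto(\vartheta\omega,[\mathsf A(\omega)v])$. Then its conditional measures on the fibres are $\mathcal B$-measurable modulo null sets.
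\end{theorem}

\subsection{Tame subspaces}\label{sec:tame}
Call a leaf \emph{regular} if it has the form $zW_\omega$ with $z\in\Z^l$ and $\omega\in\bigcup_K\Lambda_K$. Fix a normal chart on a regular leaf $W$. A subspace $F\subset V$ is \emph{tame} if
\begin{itemize}
\item $V_{>i}\subset F\subset V_{\ge i}$ for some $i$, and
\item every $f\in\cF(W)$ is a polynomial on every coset of $F$.
\end{itemize}
By Proposition \ref{p:charts}(iii), these polynomials have ordinary degree at most $D$. The zero subspace is tame. A function that is polynomial of bounded degree in each variable separately is a polynomial, so a sum of tame subspaces is tame. Hence there is a largest tame subspace.

If $V_{>i}\subset F\subset V_{\ge i}$, then a map \eqref{eq:triangular} sends the cosets of $F$ onto the cosets of $L_i(F\cap V_i)\oplus V_{>i}$. Both this map and its inverse are polynomial. So the dimension $d(W)$ of the largest tame subspace does not depend on the chart. By \eqref{eq:equiv}, we have $d(zW)=d(W)$.

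In the charts of Proposition \ref{p:charts}(iv), a limit of tame subspaces is tame. Thus $\omega\mapsto d(W_\omega)$ is upper semicontinuous on each $\Lambda_K$. By ergodicity it is almost everywhere equal to a constant $d_0$, and by semicontinuity
\begin{equation}\label{eq:lower}
d(W_\omega)\ge d_0\qquad\text{for every }\omega\in\Omega_K .
\end{equation}

\begin{proposition}\label{p:main}
If \eqref{HR} holds, then $d_0=\dim V$.
\end{proposition}

We argue by contradiction, and assume that $d_0<\dim V$ until the proof is completed in Section \ref{sec:typical}. Fix $i$ and a decomposition
\[
V_{\ge i}=B\oplus F,\qquad 0\ne B\subset V_i,\quad F\supset V_{>i},\quad\dim F=d_0 .
\]
Let $W$ be a regular leaf with $d(W)=d_0$. We call a normal chart \emph{adapted} if its largest tame subspace is $F$. Adapted charts exist, since we may change coordinates linearly in $V_i$. In an adapted chart, each $f\in\cF(W)$ has an expansion
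\begin{equation}\label{eq:expansion}
f(v+u)=\sum_{|\beta|\le D}f_\beta(v)u^\beta,\qquad v\in V_{<i}\oplus B,\quad u\in F .
\end{equation}
The coefficients $f_\beta$ are obtained from $f$ by interpolation. So they are continuous, and they depend continuously on $f$.

By \eqref{eq:triangular}, the differential of a transition map between adapted charts induces the same linear map on $V_{\ge i}/F\simeq B$ at every point. Identifying the copies of $B$ by these maps, we obtain a vector space $B(W)$ attached to the leaf. For every $y\in W$ it is canonically a subquotient of $T_yW$, and it inherits a norm $\|\cdot\|_y$. Each $z\in\Z^l$ induces an isomorphism $B(W)\to B(zW)$.

Let $\cX(W)$ be the compact space of pairs $(P,[A])$, where $P\subset B(W)$ is a line or a plane, and $A$ is as in Lemma \ref{l:function}, taken up to a nonzero scalar. Let $N$ be the product of $N_0$, the number of indices $\beta$ in \eqref{eq:expansion}, and the dimension of the space of polynomials of degree at most $rD$ on $B$.

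For $y\in W$, we define $\cD(y)\subset\cX(W)$ as the set of pairs with the following property: in every adapted chart centred at $y$, for every $f\in\cF(W)$ and every $\beta$,
\begin{equation}\label{eq:finite}
\dim\operatorname{span}\{\,P\ni b\mapsto f_\beta(e^{tA}b)\ :\ t\in\R\,\}\le N .
\end{equation}
These sets have three properties.
\begin{enumerate}
\item[(D1)] $z\cD(y)=\cD(zy)$ for $z\in\Z^l$.
\item[(D2)] The graph of $y\mapsto\cD(y)$ is closed in $W\times\cX(W)$.
\item[(D3)] The graph of $\omega\mapsto\cD(x_\omega)$ is closed over $\{\omega\in\Lambda_K:d(W_\omega)=d_0\}$.
\end{enumerate}
The first follows from \eqref{eq:equiv}. For (D2), let $y_k\to y$, and let $\xi$ be an adapted chart centred at $y$. Apply \eqref{eq:finite} in the charts $\xi-\xi(y_k)$ and pass to the limit. For (D3), approximate an adapted chart as in Proposition \ref{p:charts}(iv). The largest tame subspaces of the approximating charts converge to $F$, because any limit of them is tame of dimension $d_0$. After linear changes of coordinates tending to the identity, these charts are adapted. We can then pass to the limit in \eqref{eq:finite} again.

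\subsection{Periodic points}\label{sec:periodic}
The next lemma is the step at which the commuting diffeomorphisms are used.

\begin{lemma}\label{l:periodic}
Let $q$ be a periodic point of higher rank. If $W=W(q)$ is regular and $d(W)=d_0$, then $\cD(q)\ne\emptyset$.
\end{lemma}

\begin{proof}
The abelian group $Z_q$ acts linearly on $B(W)$, which is a subquotient of $T_qM$. Denote the action of $z$ by $\bar z$, and let $P$ be a minimal nonzero invariant subspace. Then $P$ can be identified with $\R$ or $\C$ so that $\bar z|_P$ is multiplication by a joint eigenvalue $\lambda(z)$. A discrete subgroup of $\C^\times$ has rank at most one, so $\lambda(Z_q)$ is not discrete. Its closure in $GL(P)$ therefore contains a one-parameter group $e^{tA}$, where $A$ is multiplication by a nonzero number. We claim that $(P,[A])\in\cD(q)$.

Take any adapted chart centred at $q$. In this chart, $z\in Z_q$ is an element of $G$ that fixes $0$ and permutes the cosets of $F$. Thus
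\[
z^{-1}(\bar zb+u)=b+Q_z(b,u)\qquad(b\in B,\ u\in F),
\]
where $Q_z$ is an $F$-valued polynomial of degree at most $r$. Let $f\in\cF(W)$. Then $f'=f\circ z$ also belongs to $\cF(W)$, and
\[
\sum_\beta f_\beta(\bar zb)\,u^\beta=f'\big(b+Q_z(b,u)\big)=\sum_{\beta'}f'_{\beta'}(b)\,Q_z(b,u)^{\beta'} .
\]
Compare the coefficients of $u^\beta$. We find that $f_\beta\circ\bar z$ lies in the space $\mathcal V$ of functions on $B$ spanned by the products $p\,g_{\beta'}$, where $g\in\cF(W)$, $|\beta'|\le D$, and $p$ is a polynomial of degree at most $rD$.

The space $\mathcal V$ does not depend on $z$, and $\dim\mathcal V\le N$. Its restriction to $P$ is closed under pointwise limits. Since $f_\beta$ is continuous, this restriction contains $f_\beta\circ e^{tA}$ for all $t$. This is \eqref{eq:finite}.
\end{proof}

\begin{lemma}\label{l:nonempty}
For almost every $\omega$, the set $\cD(x_\omega)$ is nonempty.
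\end{lemma}

\begin{proof}
Let $H_n$ be the set of $\omega\in\Fix(\sigma^n)\cap\Omega_K$ for which $x_\omega$ is of higher rank. By \eqref{HR} and Lemma \ref{l:closing}, we can fix $K$ so that $\limsup e^{-hn}\#H_n>0$. The measures $e^{-hn}\sum_{\omega\in H_n}\delta_\omega$ then have a nonzero limit point $\nu'\le\nu$. In particular, $\nu(\supp\nu')>0$.

Take $\omega\in\supp\nu'$ with $d(W_\omega)=d_0$. It is a limit of points $\omega^{(k)}\in\bigcup_nH_n$. By \eqref{eq:lower} and upper semicontinuity, $d(W_{\omega^{(k)}})=d_0$ for large $k$. Lemma \ref{l:periodic}, property (D3) and compactness give $\cD(x_\omega)\ne\emptyset$. So the conclusion holds on a set of positive measure. By (D1) and ergodicity, it holds almost everywhere.
\end{proof}

\subsection{Regularity along one leaf}\label{sec:typical}
So far the pair $(P,[A])$ may vary from point to point. We now show that it can be chosen constant on a leaf.

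\begin{lemma}\label{l:common}
There is a regular leaf $W$ with $d(W)=d_0$ and $\bigcap_{y\in W}\cD(y)\ne\emptyset$.
\end{lemma}

\begin{proof}
The leaf $W_\omega$ and the set $R(\omega)$ depend only on the past of $\omega$. By Fubini's theorem, we can attach a fixed future to each symbol so that almost every past is completed to a point $\omega^*\in\bigcup_K\Lambda_K$ with $d(W_{\omega^*})=d_0$. Choose measurably a basis of $B(W_\omega)$ that is orthonormal at $x_{\omega^*}$ and depends only on $\omega^*$.

The norms $\|\cdot\|_y$ on $B(W_\omega)$ vary continuously with $y$ in the compact set $R(\omega)$. Let $Y$ be the set of $\omega$ for which any two of these norms differ by a factor of at most $K_1$. We take $K_1$ so large that $\nu(Y)>0$. Membership in $Y$ depends only on the past.

Let $\vartheta\omega=\sigma^{-n(\omega)}\omega$ be the first return map of $\sigma^{-1}$ to $Y$, and let $\mathcal B$ be the $\sigma$-algebra of the past on $Y$. The return time $n(\omega)$ is $\mathcal B$-measurable. Hence $\vartheta^{-1}\mathcal B\subset\mathcal B$, and the iterates of $\mathcal B$ generate. In the chosen bases, the cocycle
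\[
\mathsf A(\omega)=a^{-n(\omega)}:B(W_\omega)\to B(W_{\vartheta\omega})
\]
is $\mathcal B$-measurable. On $Y$ we may compute its norms at the points $x_\omega$, up to a bounded factor. So $\log\|\mathsf A(\omega)^{\pm1}\|=O(n(\omega))$, which is integrable by Kac's formula. At $x_\omega$, the space $B(W_\omega)$ is an equivariant quotient of the Oseledets space of $\chi_i$. Therefore all Lyapunov exponents of $\mathsf A$ are equal, and the same holds for $\mathsf A^{\otimes4}$.

The space $\cX(W)$ embeds equivariantly in $\mathbb P(B(W)^{\otimes4})$. Namely, a line $\R b$ is sent to $b^{\otimes4}$. A plane with basis $b_1,b_2$ and endomorphism $A$ is sent to $\tau\otimes(A\otimes1)\tau$, where $\tau=b_1\otimes b_2-b_2\otimes b_1$.

By Lemma \ref{l:nonempty}, (D1) and (D3), the sets $\cD(x_\omega)$ form a measurable invariant family of nonempty compact sets. The Krylov--Bogolyubov argument \cite[\S1.6]{Arn} gives probability measures $m_\omega$ on $\cD(x_\omega)$, for almost every $\omega\in Y$, with $\mathsf A(\omega)_*m_\omega=m_{\vartheta\omega}$. By Theorem \ref{th:ledr}, the measure $m_\omega$ depends only on the past.

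Thus for almost every $\omega\in Y$, we have $\supp m_\omega\subset\cD(x_{\omega'})$ for almost every $\omega'$ with the same past. These points $x_{\omega'}$ are dense in $R(\omega)$. By (D2), the inclusion $\supp m_\omega\subset\cD(y)$ holds for all $y\in R(\omega)$. Applying this at $\vartheta^k\omega=\sigma^{-n_k}\omega$ and using (D1), we obtain the same inclusion for all
\[
y\in a^{n_k}R(\sigma^{-n_k}\omega),\qquad k\ge0 .
\]
By recurrence, for almost every $\omega$ there is $\rho>0$ such that $R(\sigma^{-n_k}\omega)$ contains $W_\rho(a^{-n_k}x_\omega)$ for infinitely many $k$. So these sets exhaust $W_\omega$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main}]
Take $W$ as in Lemma \ref{l:common}, a pair $(P,[A])$ lying in every $\cD(y)$, and a nonzero $w\in A(P)$. Fix an adapted chart $\xi$. For each $v\in V_{<i}\oplus B$, the chart $\xi-v$ is adapted and centred at $\xi^{-1}(v)$. By \eqref{eq:finite}, the functions $b\mapsto f_\beta(v+e^{tA}b)$ on $P$ span a space of dimension at most $N$.

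We apply Lemma \ref{l:function} on each coset of $P$. It shows that every $f_\beta$ is a polynomial on every line parallel to $w$. By \eqref{eq:expansion}, the subspace $F\oplus\R w$ is tame. This contradicts the maximality of $F$.
\end{proof}

By Lemma \ref{l:closing}, some $\Omega_K$ contains a periodic sequence $\omega$. Put $q=x_\omega$. By \eqref{eq:lower} and Proposition \ref{p:main}, all functions in $\cF(W(q))$ are polynomials in a normal chart, and so they are smooth. By Proposition \ref{p:charts}(i), the section $S$ is smooth on a neighbourhood of $q$ in $W(q)$. Since $S$ is invariant under a power of $a$ that fixes $q$, it is smooth along the whole leaf $W(q)$.

\subsection{Regularity in general}\label{sec:general}
It remains to spread this smoothness over $M$. The argument is a familiar bootstrap; see \cite{LP} for general results of this kind.

Replace $a$ by a power that fixes $q$. Let $\|S\|_{k,R}$ be the maximum over $j\le k$ of the supremum of $|\nabla^jS|$ on $W_R(q)$, with derivatives taken along the leaf. This number is finite. For large $R$ we have $a^{-1}W_R(q)\subset W_{R-1}(q)$. Differentiating the identity $S=a_*S$, we obtain
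\[
\|S\|_{k,R}\le e^{L-k\kappa}\|S\|_{k,R-1}+C_k\|S\|_{k-1,R-1}.
\]
Interpolation on unit balls gives, for every $\eta>0$,
\[
\|S\|_{k-1,R-1}\le\eta\|S\|_{k,R}+C_{k,\eta}\sup_M|S| .
\]
The constants do not depend on $R$. For any $k$ with $e^{L-k\kappa}\le1/2$, take $\eta=1/(4C_k)$. Then $\|S\|_{k,R}$ is bounded independently of $R$.

So all derivatives of $S$ along $W(q)$ are bounded. This leaf is dense, and its unit balls approximate every unstable unit ball in the $C^\infty$ topology. By the Arzel\`a--Ascoli theorem, $S$ is smooth along all unstable leaves, and its leafwise derivatives are continuous on $M$.

Condition \eqref{HR} is unchanged when $a$ is replaced by $a^{-1}$, so the same holds along stable leaves. By Journ\'e's lemma \cite{Jo}, a function that is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth. Applying it in local frames of $\cE$, we conclude that $S$ is smooth.

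Tensors are sections of equivariant bundles. A splitting is determined by its projections, which are tensors. The stable and unstable bundles of $a$ form a continuous $\alpha$-invariant splitting. Finally, connections are sections of a smooth affine bundle on which $\Z^l$ acts smoothly. Writing a connection as $\nabla^0+\Gamma$ with $\nabla^0$ smooth, we identify this affine bundle with the set of pairs $(\Gamma,1)$ in $(T^*M\otimes\End(TM))\oplus\R$. The action extends linearly to this vector bundle. This completes the proof of Theorem \ref{th:reg}. \qed

\section{Global rigidity}

We now deduce Theorems \ref{th:equiv} and \ref{th:symp} from Theorem \ref{th:reg} and the following result of \cite{BL}. The connections used below follow the constructions of R.~Feres \cite{Fe} and M.~Kanai \cite{Kan}.

\begin{theorem}[Y.~Benoist, F.~Labourie]\label{th:BL}
Let $a$ be a smooth transitive Anosov diffeomorphism of a closed connected manifold, with smooth stable and unstable bundles. If $a$ preserves a smooth affine connection, then it is smoothly conjugate to a hyperbolic affine automorphism of an infranilmanifold.
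\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:equiv}]
(i)$\Rightarrow$(ii). An infranilmanifold has a Riemannian metric that lifts to a left-invariant one. In this metric, the singular values of the differential of an affine map are the same at all points. Apply this to the powers of $a$.

(ii)$\Rightarrow$(iii). By J.~DeWitt and A.~Gogolev \cite{DG}, a H\"older cocycle with constant periodic exponents over a transitive Anosov diffeomorphism has a dominated splitting at every gap between the exponents. So there is a continuous $a$-invariant splitting $TM=\bigoplus E_i$ with a single periodic exponent $c_i\ne0$ on each $E_i$. By B.~Kalinin \cite{Kal}, the exponents of every ergodic measure are limits of periodic ones. Hence $\frac1n\log\|Da^nv\|\to c_i$ as $n\to\pm\infty$, uniformly over unit vectors $v\in E_i$. These growth rates characterise $E_i$, so $E_i$ is $\alpha$-invariant. We take $z_i$ to be a large power of $a$ or $a^{-1}$ that contracts $E_i$.

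(iii)$\Rightarrow$(iv). By Theorem \ref{th:reg}, the projections $\Pi_i$ onto the $E_i$ are smooth. Consider the continuous partial connections that differentiate sections of $E_i$ in the directions of $E_i$. They form an affine space over $C^0(E_i^*\otimes E_i^*\otimes E_i)$. By (iii), pull-back by $z_i$ is a contraction of this space. Its unique fixed point $\nabla^i$ is $\alpha$-invariant, because $\Z^l$ is abelian. Then
\[
\nabla_XY=\sum_i\nabla^i_{\Pi_iX}\Pi_iY+\sum_{i\ne j}\Pi_i[\Pi_jX,\Pi_iY]
\]
is a continuous invariant connection.

(iv)$\Rightarrow$(i). By Theorem \ref{th:reg}, the connection and the Anosov splitting are smooth. By Theorem \ref{th:BL}, we may assume that $M$ is an infranilmanifold and that $a$ is affine. Every $z\in\Z^l$ lifts to the canonical finite nilmanifold cover of $M$. Conjugation by a lift of $a$ permutes the finitely many lifts of $z$, so each of them commutes with a power of that lift. A homeomorphism of a nilmanifold that commutes with a hyperbolic affine automorphism is affine \cite{Wa}. Hence $z$ is affine.
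\end{proof}

\begin{proof}[Proof of Theorem \ref{th:symp}]
Let $\langle\cdot,\cdot\rangle$ be the invariant form. It defines a finite invariant measure of full support, so the Anosov element $a$ is transitive. By Theorem \ref{th:reg}, the form and the projections $\Pi^s,\Pi^u$ are smooth.

By invariance under $a$, the form vanishes on $E^s\times E^s$ and on $E^u\times E^u$. It therefore pairs $E^u$ with $E^s$ nondegenerately. For sections $X,X'$ of $E^u$ and $Y,Y'$ of $E^s$, set
\begin{align*}
\nabla_XY&=\Pi^s[X,Y], &
\langle\nabla_XX',Y\rangle&=X\langle X',Y\rangle-\langle X',\nabla_XY\rangle,\\
\nabla_YX&=\Pi^u[Y,X], &
\langle X,\nabla_YY'\rangle&=Y\langle X,Y'\rangle-\langle\nabla_YX,Y'\rangle .
\end{align*}
These formulas define a smooth $\alpha$-invariant connection. By Theorem \ref{th:equiv}, the action is algebraic. The last assertion follows because all periodic points are of higher rank in that case.
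\end{proof}

\end{document}
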